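# Coarsening after nucleation for two-dimensional Kawasaki dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lattice gas on $\mathbb Z^2$ under Kawasaki dynamics at a fixed low temperature, in the stages that follow nucleation, when droplets drain the gas and merge. We prove that these stages proceed at an algebraic rate. Suppose that the initial law is translation invariant, has polynomially decaying covariances, and has a density strictly between those of the two coexisting phases. Then the excess free energy per site at time $t$ is at most $Ct^{-c}$, and the two phases form domains whose size is at least a power of $t$. This covers both the supersaturated gas and the quench from infinite temperature. For an arbitrary translation invariant initial law we obtain a time-averaged bound on the density of interfaces. The proof shows that thermal motion makes nearby interfaces collide, and that the remaining interfaces absorb the supersaturation. We do not reach the conjectured exponent $1/3$.

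## 1 Introduction and main results

### 1.1 Background

A supersaturated gas condenses in stages. It first waits for a critical droplet. Supercritical droplets then drain the gas, and finally they compete and merge, a process called *coarsening*. For Kawasaki dynamics the first stage is analysed by Baldassarri, Gaudillière, den Hollander, Nardi, Olivieri and Scoppola [1], who find the nucleation time in exponentially large boxes as the temperature tends to zero (see also [2]). They single out the later stages as a major challenge, and the lack of monotonicity as the obstacle to working at a fixed temperature.

The present paper treats the later stages, at fixed low temperature and in infinite volume. Lifshitz and Slyozov [12] predicted that domains grow like $t^{1/3}$. For the Cahn–Hilliard equation, Kohn and Otto [10] proved that, on average in time, coarsening is no faster. The opposite bound fails for general deterministic data, because arrays of equal droplets and parallel stripes are stationary. In the particle system noise should destroy such states, but the usual canonical-path estimate controls only boxes of side $\log t$.

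For the non-conservative Glauber dynamics, the lifetime of the metastable state is known [18]. Ganguly and Gheissari [7] recently proved polynomial mixing with plus boundary conditions, improving on [13], and Gheissari and Sly [8] proved phase ordering from strongly biased initial states. These works rely on monotonicity of the dynamics. For Kawasaki dynamics, relaxation in a box with free boundary is exponentially slow [3], and to our knowledge no algebraic coarsening rate was known on $\mathbb Z^2$.

Our contributions are the following.

1. A measure that is almost invariant under local updates, at *any* chemical potential, contains few interfaces. Droplets are ruled out by moving them until they collide, and stripes by letting them fluctuate until they collide.
2. The local chemical potential is close to zero wherever a long interface is present. This is a weak form of the Gibbs–Thomson law.
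3. Conservation of mass provides an interface within a diffusive distance of most points. This rules out large metastable regions and closes a recursion for the free energy.

Several tools are borrowed. The use of entropy production follows [9], and Lemma 3.1 is in the spirit of [17]. That two interfaces rarely come close in equilibrium is the idea behind [4]. The cut-off of contours at logarithmic size also appears in [7]. Lemma 5.1 is a moving particle lemma in the style of [19, 16].

### 1.2 Kawasaki dynamics

**• Hamiltonian, generator and equilibrium.** Configurations are $\eta\in\{0,1\}^{\mathbb Z^2}$, with energy $H(\eta)=-U\sum_{\{x,y\}}\eta(x)\eta(y)$, where the sum is over nearest neighbours and $U>0$. Write $\eta^{xy}$ for $\eta$ with the values at $x$ and $y$ exchanged. Each nearest-neighbour exchange occurs at rate $e^{-\beta[H(\eta^{xy})-H(\eta)]_+}$. The law at time $t$ is $P_t$.

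Let $\partial\eta$ be the set of dual edges separating an occupied site from a vacant one, let $|\eta|$ be the number of particles, and put $b=\beta U/2$. The grand-canonical Gibbs weights are
$$e^{-b|\partial\eta|+u|\eta|},\qquad u\in\mathbb R. \tag{1.1}$$
In the notation of [1], $u=\beta(2U-\Delta)$. At $u=0$ and large $b$, a gas and a liquid coexist, with densities $\rho_-\sim e^{-2\beta U}$ and $\rho_+=1-\rho_-$.

**• Contours and free energy.** Where four edges of $\partial\eta$ meet, pair north with east and south with west. This splits $\partial\eta$ into *contours*. They are the interfaces of the triangular lattice obtained by adding the NW–SE diagonals, and become disjoint simple curves when their corners are rounded.

Let $\mu^0_\Lambda$ be the measure (1.1) in a box $\Lambda$ with $u=0$ and vacant boundary. The *excess free energy* of a translation invariant law $P$ is the specific relative entropy
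$$F(P)=\lim_{\Lambda\uparrow\mathbb Z^2}|\Lambda|^{-1}\operatorname{Ent}(P_\Lambda\mid\mu^0_\Lambda).$$
It vanishes on the two pure phases and on their mixtures.

### 1.3 Main theorems

Throughout, $\beta U$ is fixed and larger than an absolute constant.

**• Depletion and coarsening.**

**Theorem 1.1 [Decay of the free energy].** *Let $P_0$ be translation invariant with density $\rho\in(\rho_-,\rho_+)$. Suppose that $|\operatorname{Cov}(\eta(0),\eta(x))|=O(|x|^{-\alpha})$ for some $\alpha>0$. Then there are $c,C>0$ such that*
$$F(P_t)\le Ct^{-c}\qquad\text{for all }t\ge1.$$

**Corollary 1.2 [Growth of domains].** *Under the same assumptions, for all $t\ge1$, $k\ge4$, dual edges $e$ and sites $x,y$,*
$$P_t(e\text{ lies on a contour of length}\ge k)\le e^{-bk/2}+Ct^{-c},$$
$$P_t(\eta(x)\ne\eta(y))\le 12e^{-\beta U}+C|x-y|\,t^{-c}.$$

These results apply to every product law with density in $(\rho_-,\rho_+)$. Examples are the symmetric quench $\rho=\frac12$ and, for large $\beta$, the supersaturated gas with density $e^{-\beta\Delta}$, $\Delta\in(U,2U)$.

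**• General initial laws.**

**Theorem 1.3 [Disappearance of interfaces].** *There are $c,C>0$, depending only on $\beta U$, such that for every translation invariant $P_0$, every dual vertex $v$ and all $t\ge2$,*
$$\frac1t\int_0^tP_s(v\text{ lies on a contour of diameter}>\log t)\,ds\le Ct^{-c}.$$

### 1.4 Conclusion

**1.** Theorem 1.1 controls the supersaturation left in the gas as well as the surface energy of the droplets. The lower bound on the density is necessary for decay only in the sense that, outside $[\rho_-,\rho_+]$, the quantity $F$ cannot tend to zero.

**2.** The exponent $c$ is small and not explicit. In Theorem 1.1 it depends on $\beta U$, $\rho$ and $\alpha$, and the constant $C$ absorbs the nucleation time. We determine neither the exponent $1/3$ nor the lifetime of the supersaturated gas in infinite volume.

**3.** Low temperature is used in Peierls estimates and in a cluster expansion. The roughness of one-dimensional interfaces is essential in Section 4.4.

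**Outline.** Section 2 fixes notation and states the main static estimate, which is proved in Sections 3 and 4. Section 5 applies it to Kawasaki dynamics and proves Theorem 1.3. Section 6 proves Theorem 1.1 and Corollary 1.2.

## 2 Definitions and notations

**Definition 2.1.**

1. $M$ is a large absolute constant, and $b$ is large depending on $M$. Constants $C_0$ are absolute, whereas $c$ and $C$ may depend on $b$. Distances are in the $\ell^1$-norm. We ignore integer parts.

2. For a large parameter $R$, put
$$K=\log R,\quad r=MK,\quad u_0=\frac1{M^3r},\quad n=\frac{2\cdot10^4\,b}{u_0},\quad \ell=R^{1/10}.$$
Thus $e^{-r}=R^{-M}$, and $e^{Cn}$ is a power of $R$. Let $B$ be the box of side $R^{10}$ centred at the origin. Its *core* is the concentric box of side $R^9$.

3. Fix $u\in\mathbb R$ and a configuration outside $B$ with finitely many particles. Let $\mu$ be the measure (1.1) in $B$, and let $\mu_Q$ be the conditional expectation given the spins outside $Q$. For a law $P=g^2\mu$ with $g\ge0$, put
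$$\mathcal D(P)=\sum_{x\in B}\mu\big((g-\mu_{\{x\}}g)^2\big).$$

4. A contour is *small* if its diameter is at most $K$, and *large* otherwise. A *decoration* is a small contour whose interior lies in $B$. A *background* is a configuration without decorations. Erasing the decorations of $\eta$ leaves its other contours unchanged and gives the background of $\eta$.

5. Let $\bar\gamma$ be the interior of a contour $\gamma$ together with its neighbours in the triangular lattice. For any configuration $s$, let $\Omega_s$ be the set of configurations obtained by adding to $s$ mutually compatible decorations $\gamma$ such that $s$ is constant on $\bar\gamma$. Put $w(s)=\mu(\Omega_s)$ and $\mu_s=\mu(\cdot\mid\Omega_s)$. As $s$ runs over the backgrounds, the sets $\Omega_s$ partition the configuration space. We identify a set of backgrounds with the corresponding event.

6. Contours are oriented with the particles on their left. An *arc* is a run of consecutive edges of a contour, possibly all of them. A *point* of a contour is a visit to a vertex. A *geodesic* is a shortest lattice path. Edge sets are modified by addition modulo 2, which flips the spins in the enclosed region.

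7. Let $\sigma$ be $\eta$ with all contours of diameter less than $\ell$ erased. Given $\kappa>0$, a box of side $\ell$ is *pure* if either $\sigma\equiv0$ on it and its density is at most $\rho_-+\kappa$, or $\sigma\equiv1$ on it and its density is at least $\rho_+-\kappa$.

**Proposition 2.2 [Almost invariant measures].** *There is $a=a(b)$ such that the following holds for all $\kappa>0$, $R\ge R_0(b,\kappa)$, $u\in\mathbb R$, exterior configurations and laws $P$. Put $\varepsilon=R^a\mathcal D(P)$. Let $v$ be an independent uniform dual vertex of the core, and let $\Lambda$ be the box of side $\ell$ centred at $v$.*

*(a) $P(v\text{ lies on a large contour})\le R^{-1/2}+\varepsilon$.*

*(b) If $|u|\ge R^{-7}$, then the centre of $B$ lies on a contour of diameter at least $R^8$ with probability at most $R^{-20}+\varepsilon$.*

*(c) $|\Lambda|^{-1}E\operatorname{Ent}\big(P(\eta_\Lambda\in\cdot\mid v,\eta_{B\setminus\Lambda})\,\big|\,\mu^0_\Lambda\big)\le C(u^2\wedge1)+R^{-1/20}+C\sqrt\varepsilon$.*

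*(d) $P(\Lambda\text{ is not pure})\le R^{-1/20}+C\sqrt\varepsilon$.*

## 3 Local equilibrium

In this section we prove parts (a) and (b) for $|u|>u_0$, and prepare the tools for the other case.

### 3.1 Boxes of logarithmic size

Put $G=\sum_Q(g-\mu_Qg)^2$, where the sum is over the boxes $Q\subset B$ of side $n$. Then, uniformly in $u$,
$$\mu(G)\le R^C\mathcal D(P). \tag{3.1}$$
This is the canonical-path bound [14, 17]. Join two configurations $\eta,\eta'$ in $Q$ by changing sites in lexicographic order. Let $\xi$ be the configuration just before $x$ is changed, and let $\xi^*$ be the complementary hybrid. The pair $(\xi,\xi^*)$ determines $(\eta,\eta')$. Since the field terms cancel, $\mu_Q(\eta)\mu_Q(\eta')\le e^{C_0bn}\mu_Q(\xi)\mu_Q(\xi^*)$. As $\xi^*(x)\ne\xi(x)$, the sum over $\xi^*$ is at most $C$ times the heat-bath rate at $x$. This gives (3.1).

From $g^2\le2(\mu_Qg)^2+2G$ we obtain, for every event $E$,
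$$P(E)\le2\sup\mu_Q(E)+R^C\mathcal D(P). \tag{3.2}$$

**Lemma 3.1.** *Let $u\ge u_0$, and let $Q$ be a box of side $n$ centred at a dual vertex $v$. For every boundary condition, the following holds with probability at least $1-R^{-M}$: an occupied circuit in $Q$ surrounds the concentric box of side $n/4$, and $v$ is not on a large contour.*

*Proof.* Let $E$ be the event that a vacant $*$-path joins the concentric box of side $n/4$ to the complement of the one of side $n/2$. It is decreasing, so by FKG we may take $u=u_0$ to bound its probability.

Let $N$ be the number of vacancies in $Q$, and let $\mu^+$ be the measure with $u=0$ and occupied boundary. Then $\mu^+(N)\le n^2/2000$. Changing the boundary condition costs a factor at most $e^{8bn}$, so Jensen's inequality gives
$$\mu_Q(N\ge n^2/1000)\le \frac{e^{8bn}\,e^{-u_0n^2/1000}}{\mu^+(e^{-u_0N})}\le e^{-2bn}.$$
If $N<n^2/1000$, then one of the $n/4$ outer square layers of $Q$ has at most $n/250$ vacancies. Given such a layer, the law inside it is within a factor $e^{bn/125}$ of the law with occupied boundary. Under the latter, $E$ has probability at most $n^2e^{-bn/16}$, by FKG and the Peierls estimate. Summing over the layers gives $\mu_Q(E)\le e^{-n}$.

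Off $E$ the circuit exists, and we condition on the outermost one. A large contour through $v$ requires a vacant $*$-path of diameter at least $K/2$ starting next to $v$. This has conditional probability at most $e^{-bK/4}$. ∎

The symmetric statement holds for $u\le-u_0$. With (3.2), this proves Proposition 2.2(a,b) for $|u|>u_0$.

### 3.2 Integrating out the decorations

For a small contour $\gamma$ and $i\in\{0,1\}$, let $Z_i(\gamma)$ be the partition function of its interior when the interior sites adjacent to the exterior have value $i$. Put
$$\zeta_i(\gamma)=e^{-b|\gamma|}Z_{1-i}(\gamma)/Z_i(\gamma).$$
Call the phase $i$ *admissible* if $|u|\le u_0$ or $(2i-1)u>0$. In that case $\zeta_i(\gamma)\le e^{-(b-1)|\gamma|}$. For $|u|\le u_0$ this follows by flipping the interior, which has at most $K|\gamma|$ sites. In the other case it follows because $Z_1/Z_0$ increases with $u$, by FKG, and equals 1 at $u=0$. The first two $u$-derivatives of $\log\zeta_i(\gamma)$ are at most $|\gamma|^4$ in absolute value.

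Let $Z_Q(s)$ be the partition function of the decorations with interior in $Q$ that can be added to $s$, normalised by the weight of $s$. By the standard rewriting [6, Chapter 7], it is a polymer partition function in which $\gamma$ has weight $\zeta_i(\gamma)$, where $i$ is the value of $s$ on $\bar\gamma$. When these weights obey the bound above, the Kotecký–Preiss theorem [11] expands its logarithm into clusters. Grouping the clusters by the union $A$ of their sets $\bar\gamma$, we get
$$\log Z_Q(s)=\sum_{A,\,i}\Phi_i(A)\,1\{s\equiv i\text{ on }A\},\qquad \sum_{A\ni x}|\partial_u^j\Phi_i(A)|\,e^{\operatorname{diam}A}\le\frac1{4M}\quad(j=0,1,2). \tag{3.3}$$
The sets $A$ are connected. For $A\subset Q$ the coefficients are translation invariant and independent of $Q$. At $u=0$ we have $\Phi_0=\Phi_1$.

Now let $|u|\le u_0$. In (3.3), drop the sets of diameter greater than $r/10$. From $1\{s\equiv i\text{ on }A\}$ subtract the fraction of sites of $A$ with value $i$. The subtracted terms are affine in $s$, and change $u$ into some $\hat u$ with $|\hat u-u|\le|u|/2$. What remains vanishes unless $\partial s$ crosses $A$, and we share it equally among the crossing edges. This defines a translation invariant function $\psi$ and
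$$W(s)=-b|\partial s|+\hat u|s|+\sum_{e\in\partial s}\psi(e,s),$$
with the following properties.

- If $s$ and $s'$ differ only within distance $R^{10}/3$ of the origin, then $w(s')/w(s)$ is within a factor 2 of $e^{W(s')-W(s)}$.
- We have $|\psi|\le1/M$, and $\psi(e,s)$ depends only on the spins within distance $r/10+1$ of $e$.
- Changing spins at distance at least $d$ from $e$ changes $\psi(e,s)$ by at most $C_0e^{-d}$.

### 3.3 Paths of backgrounds

Let $|u|\le u_0$. A *path* is a sequence of configurations $s_0,\dots,s_k$, with $k\le R^{40}$, in which consecutive terms differ only in a box of side $n/2$ within distance $R^{10}/4$ of the origin. Suppose that each background $s$ in a set $\mathcal S$ is given a random path starting at $s$. We pad the paths to a common length. The *load* of step $i$ at $\eta$ is
$$\sum_{s\in\mathcal S}E\Big[\frac{w(s)}{w(s_i)}\,1\{\eta\in\Omega_{s_i}\}\Big].$$
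If $s$ can be recovered from $\eta$ and a label, then the load is at most the number of labels times the largest ratio $w(s)/w(s_i)$.

**Lemma 3.2.** *If all loads are at most $R^C$, and the last one is at most $\Xi\,1_{\mathcal T}(\eta)$, then*
$$P(\mathcal S)\le4\,\Xi\,P(\mathcal T)+R^{C'}\mathcal D(P).$$

*Proof.* Fix a path and draw $X_0$ from $\mu_{s_0}$. Choose a box $Q$ of side $n$ that contains the $r$-neighbourhood of the set where $s_{i-1}$ and $s_i$ differ. Keep the family $\tau$ of decorations of $X_{i-1}$ whose interior is not in $Q$. Replace $s_{i-1}$ by $s_i$, and resample the other decorations from $\mu_{s_i}(\cdot\mid\tau)$. Call the result $X_i$.

Let $s^\tau$ be $s$ with $\tau$ added. The weight of $\tau$ under $\mu_s$ is the Gibbs weight of $s^\tau$ times $Z_Q(s^\tau)$. By (3.3), the ratio of these weights for $s_{i-1}$ and $s_i$ depends on $\tau$ only through sets $A$ that meet the modified region and have diameter at least $r/2$. Hence the two laws of $\tau$ are within a factor $\exp(C_0n^2e^{-r/2})$ of each other. By induction, the law of $X_i$ is at most $2\mu_{s_i}$.

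Since $X_{i-1}$ and $X_i$ agree outside $Q$, we have $(g(X_i)-g(X_{i-1}))^2\le2G(X_i)+2G(X_{i-1})$. Therefore
$$g(X_0)^2\le2g(X_k)^2+8k\sum_{i=0}^kG(X_i).$$
Take expectations, multiply by $w(s_0)$ and sum over $\mathcal S$. Since $w(s_i)\mu_{s_i}=\mu\,1_{\Omega_{s_i}}$, the claim follows from (3.1). ∎

## 4 Motion of interfaces

In this section we finish the proof of Proposition 2.2. Until Section 4.5 we assume that $|u|\le u_0$. An event is *negligible* if its probability is at most $R^{-M/2}+R^C\mathcal D(P)$.

### 4.1 Interfaces are isolated

A *shortcut* consists of one arc, or of two edge-disjoint arcs within distance $Mr$ of each other, with two properties. Each arc has length at most $2Mr$. Their endpoints can be paired by geodesics that save at least $K$ edges in total.

A background is *tame* if

- (T1) it has no shortcut within distance $R^{10}/4$ of the origin, and
- (T2) within distance $R^{10}/8$ of the origin, any two points of contours at distance at most $r$ are joined by an arc of length at most $2r$.

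In a tame background, the contours in this region are longer than $2Mr$, and
$$\text{points at distance }d\le r\text{ are joined by an arc of length at most }d+K. \tag{4.1}$$

**Lemma 4.1.** *The set $\mathcal T$ of backgrounds that are not tame satisfies $P(\mathcal T)\le R^{30-M}+R^C\mathcal D(P)$.*

*Proof.* Replacing given arcs by the geodesics is injective, saves $K$ edges and flips at most $(12Mr)^2$ sites. There are at most $e^{C_0Mr}$ choices of arcs at a given location. So a shortcut there has $\mu_Q$-probability at most $e^{C_0Mr-bK}\le e^{-r}$. By (3.2), it remains to treat backgrounds that satisfy (T1) and violate (T2), at points $x$ and $y$ say.

*Geometry.* By (T1), the arcs $\alpha,\alpha'$ of length $2Mr$ centred at $x,y$ are edge-disjoint. Take $x$ as the origin, and let $a_1,\dots,a_4$ be their endpoints. Then $|a_i|\le Mr+r$. Since no pairing is a shortcut, $|a_i-a_j|>2Mr-2r$ for $i\ne j$.

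It follows that no two endpoints have a component of at least $2r$ in the same axis direction, and that $|a_i|>Mr-3r$. So each of the four half-arcs follows its own axis direction, takes at most $6r$ steps in other directions, and stays within distance $7r$ of its half-axis. As $\alpha$ and $\alpha'$ cannot cross, the two halves of $\alpha$ are perpendicular. Say they point east and north.

No other contour point $y'$ lies within distance $Mr/10$ of $x$. Indeed, by (T1) the arc of length $2Mr$ centred at $y'$ would be edge-disjoint from $\alpha$ and $\alpha'$. One of its endpoints would have a component of at least $0.4Mr$ in the direction of some $a_i$. Pairing this endpoint with $a_i$, and the two remaining endpoints with each other, gives total length at most $3.4Mr+2r$. This would be a shortcut.

*Rounding the corner.* Put $k=Mr/50$. Replace the part of $\alpha$ within $k$ steps of $x$ by a random geodesic from its eastern end to its northern end. The first $14r$ steps go north, the last $14r$ steps go west, and the middle part is uniform. The middle part has both coordinates at least $8r$, so it meets no contour. There are at least $2^{k-32r}$ choices.

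The length does not increase, and the other terms of $W$ change by at most $C_0r$. Label $s$ by $(\alpha,\alpha')$, which takes at most $e^{C_0r}(2M)^{24r}$ values. The label gives $\partial s$ within distance $Mr/10$ of $x$. The background of $\eta$ gives the rest of $\partial s$, and also the middle part of the geodesic. The load of this one-step path is thus at most
$$e^{C_0r}(2M)^{24r}\,2^{-Mr/50}\le e^{-r}.$$
Apply Lemma 3.2, with the whole space as the final set. ∎

### 4.2 Shifting an arc

Let $s$ be tame, and let $\gamma$ be an arc within distance $10R^9$ of the origin. Obtain $\gamma'$ by trimming at most $r/8$ edges from each end of $\gamma$, and let $|z|\le K$. A *shift* $s'$ of $s$ replaces $\gamma$, modulo 2, by $\gamma'+z$ and two *connectors*. These are lattice paths of length at most $r/8$ that join the ends of $\gamma$ to those of $\gamma'+z$.

Let $h$ be the end-to-end vector of $\gamma'$, and put $z\wedge h=z_1h_2-z_2h_1$. Let $S$ be $|\gamma|-|\gamma'|$ minus the length of the connectors.

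**Lemma 4.2.** *We have*
$$W(s')-W(s)\ge bS+\hat u\,(z\wedge h)-C_0r.$$
*Moreover, $s$ can be recovered from any $\eta\in\Omega_{s'}$ and a label with at most $e^{C_0r}$ values.*

*Proof.* For an oriented edge $e$, let $\omega_e$ be the winding number of the loop formed by $e$, $e+z$ and two translates of a fixed geodesic from $0$ to $z$. It is supported within distance $K+1$ of $e$. With the appropriate orientation,
$$\sum_x\omega_e(x)=z\wedge e,\qquad\sum_{e\in\partial s}\omega_e=s(\cdot-z)-s.$$
We have $s'\equiv s+\sum_{e\in\gamma'}\omega_e+\omega'$ modulo 2, where $\omega'$ is supported within distance $r/4$ of the ends of $\gamma$.

Let $x$ be farther than $r/2$ from both ends. By (4.1), either all the edges of $\partial s$ within distance $r/8+K+1$ of $x$ belong to $\gamma'$, or none does. So on the ball of radius $r/8$ about $x$, the configuration $s'$ equals $s(\cdot-z)$ or $s$, and the congruence is an equality.

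Consequently $|s'|-|s|=z\wedge h+O(r^2)$. Also, all but $C_0r$ edges of $\partial s$ and $\partial s'$ are matched with equal values of $\psi$. This proves the inequality. The same observation shows that any decoration of $s'$ lies within distance $r/2$ of the ends.

The label records $z$, the trimming, the connectors, and the arcs of length $4r$ centred at the two ends. By (T2) it gives $\partial s$ within distance $r$ of the ends. The remaining part of $\gamma'+z$ is an arc of a large contour of $\eta$, and is found by following that contour. Undoing the shift gives the rest of $\partial s$. ∎

We reach a shift along the following path. Shift longer and longer initial parts of $\gamma'$, with geodesic connectors, and then put in the two final connectors one at a time. Every term is a shift of $s$. If the area term $\hat u(z\wedge h)$ stays above $-C_0r$ along the way, then Lemma 4.2 bounds all loads by $R^C$.

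### 4.3 Droplets: $R^{-7}\le|u|\le u_0$

*Large droplets grow.* Put $d=C_2r/|u|$, where $C_2$ is a large absolute constant, and note that $2d\le R^8$. Suppose that a contour of a tame background meets the core and has diameter at least $2d$. Then near the core it contains a minimal arc whose horizontal or vertical extent is $d$. The endpoints of this arc are extremal in that coordinate.

Shift the arc by one unit in the perpendicular direction, with the sign that makes the area term positive. This term is non-negative along the whole path, and ends at $|\hat u|d\ge C_2r/2$. For large $C_2$ the last load is at most $e^{-r}$. By Lemma 3.2 such backgrounds are negligible. Together with Lemma 4.1, this proves Proposition 2.2(b).

*The other droplets collide.* Consider the remaining tame backgrounds in which two different contours meet the same row of the core. Choose such a pair. Translate one of them towards the other, one unit at a time, and stop at the first background that is not tame. This happens within $R^9$ translations, since (T2) fails before the contours touch.

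Each translation is a shift of a whole contour, and its area term stays above $-2d|\hat u|\ge-3C_2r$. A completed translation leaves $W$ unchanged, because the other contours are farther away than the range of $\psi$. It is undone by a label that gives one edge of the contour and the total displacement. So the last load is at most $R^{100}1_{\mathcal T}$, and all loads are at most $R^C$. By Lemmas 3.2 and 4.1, these backgrounds are negligible.

In all other tame backgrounds, each row of the core has at most $R^8+1$ vertices on large contours. This proves Proposition 2.2(a) in the present case.

### 4.4 Stripes: $|u|<R^{-7}$

Here the area terms of the shifts we use are at most 1 in absolute value.

**Step 1: interfaces do not turn back.** A *window* is an arc of length $r/10$. Suppose that a tame background has an arc of length at most $R^4$, within distance $R^4$ of the core, that begins and ends with edge-disjoint windows. Suppose that these windows advance by at least $K$ and by at most $-K$, respectively, along some axis direction $e$.

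Shift the part between the windows by $-Ke$, with geodesic connectors. This saves $2K$ edges, so the last load is at most $e^{C_0r-2bK}\le e^{-r}$. These backgrounds are negligible, and we discard them.

In a remaining tame background, take an arc of length at most $R^4$ that meets the core, and cut it into windows. After reflecting the axes, each window advances by more than $-K$ in both coordinates. (Nothing below depends on which of the two pairing rules is in force.) Call $x_1+x_2$ the *level* of $x$. By (T1), each window gains at least $r/10-5K$ levels, so it has at most $3K$ descending steps. In particular, every contour meeting the core is longer than $R^4$.

Call a contour vertex $v$ in the core *enclosed* if, for each of the four diagonal vectors $z=(\pm1,\pm1)$, there is a contour vertex $v+kz$ with $r<k\le R$. Among any $R$ consecutive vertices of a diagonal, at most $r+1$ contour vertices fail this for a given $z$ along that diagonal. So the contour vertices that are not enclosed have density at most $C_0r/R$. It suffices to show that the set $\mathcal S$ of remaining backgrounds with an enclosed vertex is negligible.

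**Step 2: gates.** For $s\in\mathcal S$ choose an enclosed vertex $v$, and take its level to be 0. Let $\gamma$ be the arc extending $R^3$ steps on both sides of $v$. The vertices of $\gamma$ at level 0 are within distance $2r$ of $v$. Hence the enclosing vertices in the directions $\pm(1,-1)$ are not on $\gamma$.

Let $n_j$ be the number of edges of $\gamma$ between levels $j$ and $j+1$. A level $j$ with $|j|\le R^3/4$ is a *gate* if
$$n_{j-1}=n_{j+1}=1,\qquad n_j\le3,\qquad\sum_{0<|k|\le r}n_{j+k}\,e^{-|k|}\le600.$$
At a gate, $\gamma$ passes from level $j$ to level $j+1$ by one of the words NWN, N, E, ESE, where the letters are compass steps. The word changes $x_1-x_2$ by an *offset* $o_j\in\{-3,-1,1,3\}$. The part of $\gamma$ before the word has levels below $j$, and the part after it has levels above $j+1$.

At most a fraction $C_0/M$ of the steps descend, and $n_j>1$ requires a descending step between levels $j$ and $j+1$. By this and Markov's inequality, all but $R^3/50$ of the levels with $|j|\le R^3/4$ are gates with $n_j=1$.

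Call $j\in[2r,R^3/4]$ *active* if $j$ and $-j$ are gates and $|o_{-j}+o_j|\le2$. Some residue class modulo $2r$ contains at least $R^3/(10r)$ active values. Fix such a class, and consider only its active values.

For each active $j$ we may change $o_{-j}$ and $o_j$ while keeping their sum fixed. There are at least three possible values of $o_{-j}$. A change is a shift, by at most three multiples of $(1,-1)$, of the part of $\gamma$ between the two gates. It alters neither the set of active values nor the shape of $\gamma$ near the other gates.

If the background is tame before the change, then by (T2) the moving part stays away from all edges outside $\gamma$. The parts of $\gamma$ itself are separated by their levels. So the result is a background in which $\gamma$ is still an arc.

In such a change, $W-\hat u|s|$ varies by the increment of a function $F_j(o_{-j})$. Namely, $F_j$ is $-b$ times the length of the two words, plus the sum of $\psi$ over the edges of $\gamma$ within $r/2$ levels of the two gates, computed as if $\gamma$ were the only contour. This function does not depend on the other offsets. The value of $\psi$ on an edge $k$ levels from a gate varies by at most $C_0e^{-k}$, so $F_j$ has oscillation at most $C$. The field term $\hat u|s|$ varies by at most $C_0R^{-7}R^6\le1$ over all choices of offsets.

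**Step 3: resampling the gates.** Let $q_j$ be the law proportional to $e^{F_j}$. Draw new offsets independently from the laws $q_j$. The resulting displacement of $v$, in units of $(1,-1)$, is a sum of $N\ge R^3/(10r)$ independent integer variables whose atoms are all at most $1-c$. By the Kolmogorov–Rogozin inequality [15], the atoms of the sum are at most $C/\sqrt N$. So the displacement exceeds $R$ in absolute value with probability at least $\frac12$. Condition on this event.

Install the new offsets one pair at a time, and stop at the first background that is not tame. The procedure does stop. Otherwise the image of $v$ would come within distance 6 of an enclosing vertex, contradicting (T2).

Label a completed stage by the first and last edges of $\gamma$, the reflection of the axes, the original position of $v$, the residue class and the number $i$ of pairs treated. The current background $s'$ and the label determine $s$, apart from its first $i$ offsets $o$. If $o'$ denotes the current values of these offsets and $q$ the product of the first $i$ laws $q_j$, then
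$$\frac{w(s)}{w(s')}\le C_0\,\frac{q(o)}{q(o')}.$$
The probability of having drawn $o'$ is at most $2q(o')$. Summing over $o$, we see that each label contributes at most $C_0$ to the load.

So the last load is at most $R^{100}1_{\mathcal T}$. By Lemma 4.2, the loads between completed stages are at most $R^C$. Lemmas 3.2 and 4.1 show that $\mathcal S$ is negligible. This completes the proof of Proposition 2.2(a).

### 4.5 Pure phases

We now prove parts (c) and (d), for any $u$. By (a), outside an event of probability $R^{-1/4}+R^C\mathcal D(P)$, no large contour meets the box of side $3\ell$ centred at $v$. The background then has a constant value $i$ on that box, and $\sigma\equiv i$ on $\Lambda$. By Lemma 3.1 and (3.2), we may also assume that $i$ is admissible.

A *unit* is an outermost decoration together with the configuration inside it. Condition on the background and on the units not contained in $\Lambda$. Let $\nu^u$ be the conditional law under $\mu$.

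Let $V\subset\Lambda$ be a rectangle with a side longer than $4r$. Cover it by two rectangles $V_1,V_2$ in which that side is reduced by a factor $3/4$. Given the units not contained in $V$, consider those not contained in $V_1$ and those not contained in $V_2$. By (3.3), their joint law is within a factor $1\pm R^{-1}$ of a product. Their maximal correlation is therefore below $\frac12$, which gives the two-block inequality [14]
$$\operatorname{Var}_V(g)\le2E\operatorname{Var}_{V_1}(g)+2E\operatorname{Var}_{V_2}(g).$$
Here $\operatorname{Var}_V$ is the variance given the units not contained in $V$.

After $O(\log R)$ iterations, each rectangle lies in a box $Q$ of side $n$. Its conditional variance is then at most the conditional mean of $(g-\mu_Qg)^2$. By (3.1), the $\mu$-mean of $\operatorname{Var}_{\nu^u}(g)$ is at most $R^C\mathcal D(P)$. Hence the conditional law under $P$ is, on average, within total variation distance $C\sqrt\varepsilon$ of $\nu^u$.

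Differentiating (3.3) shows that the number of particles in $\Lambda$ has variance at most $C|\Lambda|$ under $\nu^{u'}$, for all $u'$ between $0$ and $u$. It also shows that the mean density under $\nu^0$ tends to $\rho_-$ for $i=0$, and to $\rho_+$ for $i=1$, as $R\to\infty$. The mean density increases with $u$, with bounded derivative, and $i$ is admissible. Chebyshev's inequality now gives (d).

The variance bound also gives $\operatorname{Ent}(\nu^u\mid\nu^0)\le Cu^2|\Lambda|$. Moreover $\nu^0\le e^{CK\ell}\mu^0_\Lambda$. Indeed, the conditioning affects only a boundary layer of width $K+2$, and by the Peierls estimate the absence of large contours has probability at least $\frac12$ at $u=0$ with constant boundary. Thus
$$\operatorname{Ent}(\nu^u\mid\mu^0_\Lambda)\le C(u^2\wedge1)|\Lambda|+CK\ell.$$
Changing a law by $\delta$ in total variation changes its entropy relative to $\mu^0_\Lambda$ by at most $C\delta|\Lambda|+\log2$. Extra conditioning can only increase the mean relative entropy. This proves (c). ∎

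## 5 The conservative dynamics

In this section we show that Kawasaki dynamics produces measures to which Proposition 2.2 applies.

### 5.1 Entropy production

We work on a torus of side $L\ge t^2$. The initial law is the restriction of $P_0$ to a box of side $L$, translated uniformly on the torus. Since the rates are bounded and local, the laws at each fixed time converge locally to those on $\mathbb Z^2$ as $L\to\infty$.

Let $\pi$ be the measure on the torus proportional to $e^{-b|\partial\eta|}$. For a translation invariant law $P=g^2\pi$, put
$$I_{xy}=\pi\big((g(\eta^{xy})-g(\eta))^2\big),\qquad D=D(P)=\max_{|x-y|=1}I_{xy}.$$
The function $f(s)=L^{-2}\operatorname{Ent}(P_s\mid\pi)$ satisfies
$$f(0)\le C,\qquad f'(s)\le-cD(P_s). \tag{5.1}$$
By subadditivity of entropy, $F(P_t)\le\liminf_{L\to\infty}f(t)$. It therefore suffices to prove estimates on the torus that are uniform in $L$.

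Let $\theta_x$ be the odds under $\pi$ that $x$ is occupied, given all other sites. It takes five values.

**Lemma 5.1.** *Let $z_0,\dots,z_k$ be sites on a line with spacing 2. For the forms $I$ computed under $\pi$ conditioned on any values of the other spins,*
$$I_{z_0z_k}\le Ck\sum_jI_{z_jz_{j+1}}.$$
*Consequently $I_{xy}\le C|x-y|^2D$ for all $x,y$.*

*Proof.* Under the conditioning the sites $z_j$ are independent. We use induction on the number of different odds among the interior sites. Choose one such value. Let $w_0,w_1,\dots$ be the interior sites with that value together with the two endpoints, in order. Let $k_j$ be the number of steps from $w_j$ to $w_{j+1}$.

The exchange of the endpoints is a product of exchanges of consecutive $w_j$, each used at most twice. Every partial product changes the measure by a bounded factor, because all but two of these sites have equal odds. By Cauchy–Schwarz,
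$$I_{z_0z_k}\le C\sum_j\frac{k}{k_j}\,I_{w_jw_{j+1}}.$$
The induction hypothesis applies to each gap.

For the last claim, writing one exchange as a product of three gives $I_{xy}\le C(I_{xz}+I_{zy})$. This handles distance 2, parity and a change of direction. ∎

### 5.2 Reservoirs

Put
$$m=t^{1/10},\qquad R=m^{1/(a+100)}.$$
A *reservoir* $Y$ consists of $m$ consecutive sites on a horizontal or vertical line with spacing 2. Let $\theta$ be the most frequent value of $\theta_y$ in $Y$, with a fixed rule for ties, and let $Y^*=\{y\in Y:\theta_y=\theta\}$. These depend only on the spins outside $Y$, and $|Y^*|\ge m/5$.

If $Y^*$ has $m_1$ occupied and $m_0$ vacant sites, put
$$p_Y=\frac{m_1}{m_1+\theta m_0}.$$
This quantity measures the chemical potential, with $p_Y=\frac12$ corresponding to $u=0$. Changing one spin of $Y$ changes it by at most $C/m$.

**Lemma 5.2.** *Let $\lambda\ge m$, and let $Y,Y'$ be reservoirs at distance between 2 and $10\lambda$. Then*
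$$E(p_Y-p_{Y'})^2\le C\lambda^2D+C/m.$$
*The same bound holds for $E[1_A(p_Y-p_{Y'})^2]$ when $Y$ and $Y'$ are disjoint parts of a fixed progression $Z$ of at most $10\lambda$ sites with spacing 2, and both the event $A$ and the choice of $Y'$ depend only on the spins outside $Z$.*

*Proof.* For $x\in Y^*$ and $y\in Y'^*$ put
$$J_{xy}=\theta'\eta(x)(1-\eta(y))-\theta(1-\eta(x))\eta(y).$$
The product $\pi J_{xy}$ changes sign under the exchange of $x$ and $y$. With $\varphi=p_Y-p_{Y'}$, we have
$$\sum_{x,y}J_{xy}=(m_1+\theta m_0)(m_1'+\theta'm_0')\,\varphi.$$
Antisymmetrising $\varphi g^2$ and using Cauchy–Schwarz gives
$$E[J_{xy}\varphi]\le C\sqrt{I_{xy}\,E\varphi^2}+C/m.$$
Summing over $x,y$, we get $E\varphi^2\le Cm^{-2}\sum_{x,y}I_{xy}+C/m$. Now apply Lemma 5.1. For the second claim, do this for each configuration outside $Z$ and then sum. ∎

Let $Y$ be a reservoir at distance between 2 and $10m$ from $B$. Let $\mathcal F$ be generated by the spins outside $B\cup Y^*$ and the number of particles in $B\cup Y^*$. On each atom of $\mathcal F$, $p_Y$ varies by at most $C|B|/m$. Choose an $\mathcal F$-measurable $p^*\in(0,1)$ within $C|B|/m$ of $p_Y$, and define $u$ by
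$$e^u=\frac{p^*}{1-p^*}.$$
Let $P^{\mathcal F}$ be the conditional law of the spins in $B$. Let $\varepsilon=R^a\mathcal D(P^{\mathcal F})$, computed with this $u$ and the given boundary spins.

**Lemma 5.3.** *For every $A\in\mathcal F$,*
$$E[1_A\,\varepsilon]\le m^3D+R^{-50}P(A).$$
*The same holds when Proposition 2.2 is used with a parameter $R'\le R$.*

*Proof.* Exchanges between $B$ and $Y^*$ preserve the atoms of $\mathcal F$, so we can work in one atom. Fix $x\in B$ and a configuration $\xi$ in $B$ with $\xi(x)=0$. Let $\xi^x$ be $\xi$ with $x$ occupied, and let $m_1,m_0$ be the reservoir counts that go with $\xi$.

By the reverse triangle inequality in $\ell^2$, the part of $\sum_{y\in Y^*}I_{xy}$ that comes from $\xi$ is at least
$$\Big(\sqrt{m_1P^{\mathcal F}(\xi)}-\sqrt{\theta(m_0+1)P^{\mathcal F}(\xi^x)/\theta_x}\Big)^2.$$
Divide by $m_1+\theta m_0$, which is of order $m$. Replace the two coefficients by $p^*$ and $1-p^*$. Since $(\sqrt y-\sqrt{y'})^2\le|y-y'|$, this adds an error of at most $C|B|m^{-1}(P^{\mathcal F}(\xi)+P^{\mathcal F}(\xi^x))$.

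With $P^{\mathcal F}=g^2\mu$, the resulting expression equals $p^*\mu(\xi)(g(\xi)-g(\xi^x))^2$. The heat-bath rate for filling $x$ is at most $Cp^*$. Summing over $\xi$, $x$ and the atoms in $A$, and using Lemma 5.1, we obtain
$$E[1_A\,\mathcal D(P^{\mathcal F})]\le C|B|\big(m^2D+P(A)|B|/m\big).$$
The choice of $R$ gives the claim. ∎

*Proof of Theorem 1.3.* Apply Proposition 2.2(a) to $P_s^{\mathcal F}$, and use Lemma 5.3 and translation invariance. Since $K\le\log t$, the probability in the theorem is at most $2R^{-1/2}+m^3D(P_s)$. By (5.1) its time average is at most $Ct^{-c}$. Let $L\to\infty$. ∎

## 6 Depletion of the gas

In this section we prove Theorem 1.1. Constants may now depend on $P_0$.

### 6.1 The chemical potential at an interface

We need Proposition 2.2(b) with an error small enough to be summed along a line of length $\sqrt t$.

**Lemma 6.1.** *Let $v$ be a dual vertex and let $Y$ be a reservoir at distance between $2\ell$ and $5m$ from $v$. For large $t$,*
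$$P\big(v\text{ lies on a contour of diameter}\ge\ell,\ |p_Y-\tfrac12|\ge R^{-1/20}\big)\le t^{-1}+m^4D.$$

*Proof.* Put $R'=R^{1/110}$, so that $R'^{11}=\ell$. Choose a constant $k$ with $R'^{-k}\le t^{-1}$. For $1\le j\le k$, let $E_j$ be the event that some vertex on the square of radius $2jR'^{10}$ about $v$ lies on a contour of diameter at least $R'^8$. A contour of diameter at least $\ell$ through $v$ implies all these events. Put
$$y_j=P\big(E_1\cap\dots\cap E_j,\ |p_Y-\tfrac12|\ge\tfrac12(1+j/k)R'^{-6}\big).$$

Centre a box $B$ of side $R'^{10}$ at a vertex of the $j$-th square. The events $E_1,\dots,E_{j-1}$ are measurable with respect to the corresponding $\mathcal F$. The gap between consecutive thresholds is much larger than $|p^*-p_Y|$. Hence, between the conditions on $p_Y$ in $y_j$ and $y_{j-1}$, we can insert an $\mathcal F$-measurable condition on $p^*$. That condition implies $|u|\ge R'^{-7}$.

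Apply Proposition 2.2(b) with parameter $R'$, use Lemma 5.3, and sum over the vertices of the square. This gives
$$y_j\le R'^{-1}y_{j-1}+CR'^{10}m^3D.$$
Iterating proves the lemma. ∎

### 6.2 Free energy and dissipation

Let $\Theta\ge1$ be a constant to be chosen later, and put $\lambda=\sqrt{\Theta t}$. Let $\phi\ge0$ be supported in a box $\Lambda_\lambda$ of side $\lambda$, with sum 1 and increments at most $C_0\lambda^{-3}$. Write $\bar\eta=\sum_x\phi(x)\eta(x)$.

**Lemma 6.2.** *There are $\kappa,c,C>0$, independent of $\Theta$, such that for $t\ge t_0(\Theta)$ and every translation invariant $P$ with $D\le t^{-1/2}$,*
$$L^{-2}\operatorname{Ent}(P\mid\pi)\le C\lambda^2D+C\,P(|\bar\eta-\rho|\ge\kappa)+Ct^{-c}.$$

*Proof.* Tile the torus by boxes of side $\ell$, ordered row by row from the bottom. Up to an error $CL^2/\ell$, the entropy $\operatorname{Ent}(P\mid\pi)$ is the sum over these boxes $\Lambda$ of the mean entropy, relative to $\mu^0_\Lambda$, of the law of $\eta_\Lambda$ given the earlier boxes.

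Place $B$ so that the centre of $\Lambda$ is uniform in its core, and place a horizontal reservoir $Y$ above $B$. Except for a fraction $O(m/L)$ of the boxes, $Y$ lies in later boxes. The earlier boxes are then measurable with respect to $\mathcal F$ and $\eta_{B\setminus\Lambda}$. Since $u^2\wedge1\le C_0(p^*-\frac12)^2$, Proposition 2.2(c) and Lemma 5.3 give
$$L^{-2}\operatorname{Ent}(P\mid\pi)\le C\,E(p_Y-\tfrac12)^2+Ct^{-c}. \tag{6.1}$$
By translation invariance we may now place $Y$ at distance $2\lambda$ from $\Lambda_\lambda$.

Call a row or column of $\Lambda_\lambda$ *cut* if a contour of diameter at least $\ell$ crosses it. Fix a row. Take a progression $Z$ with spacing 2 on a parallel line at distance $3\ell$, extending $5m$ beyond both ends of the row. Whether and where the row is first cut depends only on the spins outside $Z$.

Let $Y_0$ be the reservoir at the start of $Z$, and let $Y'$ be a reservoir in $Z$ next to the first cut. Lemma 5.2 compares $p_Y$ with $p_{Y_0}$, and $p_{Y_0}$ with $p_{Y'}$. Lemma 6.1, summed over the possible positions of the cut, compares $p_{Y'}$ with $\frac12$. Since $m^4\le\lambda$, we obtain
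$$E\big[1\{\text{the row is cut}\}\,(p_Y-\tfrac12)^2\big]\le C\lambda^2D+Ct^{-c}. \tag{6.2}$$
The same holds for columns.

Call $\Lambda_\lambda$ *mixed* if a fraction at least $\kappa$ of its rows, or of its columns, is cut. Averaging (6.2) bounds $E[1_{\text{mixed}}(p_Y-\frac12)^2]$ by $C\lambda^2D+Ct^{-c}$.

If the box is not mixed, then $\sigma$ takes the same value on all uncut rows, since they all meet an uncut column. By Proposition 2.2(d), Lemma 5.3 and Markov's inequality, with probability at least $1-Ct^{-c}$ all but a fraction $\kappa$ of the sub-boxes of side $\ell$ are pure. When both hold,
$$\bar\eta\le\rho_-+C_0\kappa\qquad\text{or}\qquad\bar\eta\ge\rho_+-C_0\kappa.$$
For small $\kappa$, either alternative implies $|\bar\eta-\rho|\ge\kappa$. Combining these bounds with (6.1) proves the lemma. ∎

### 6.3 Transport of mass

**Lemma 6.3.** *For $s\ge0$, $\delta>0$ and $\tau\ge\delta\lambda$, the dynamics on the torus satisfies*
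$$\mathbb P(|\bar\eta_{s+\tau}-\bar\eta_s|\ge\delta)\le\frac{C\tau}{\delta^2\lambda^2}\big(f(s)+\lambda^{-2}\big).$$

*Proof.* Let $\Psi(\eta)=\sum_x\chi(x)\eta(x)$, where the increments of $\chi$ are at most 1. For the stationary process we have Davies' bound [5]:
$$\mathbb E_\pi\, e^{\Psi(\eta_\tau)-\Psi(\eta_0)}\le\exp\Big(C_0\tau\sum_{|x-y|=1}(\chi(x)-\chi(y))^2\Big).$$
It holds because the symmetric part of the generator conjugated by $e^\Psi$ is at most $\sum_{\{x,y\}}(\cosh(\chi(x)-\chi(y))-1)$.

Take $N\ge cL^2/\lambda^2$ well separated translates of $\Lambda_\lambda$. Let $N'$ be the number of them whose weighted density changes by at least $\delta$ in time $\tau$. Put $\vartheta=c\delta\lambda^4/\tau$. For a subset of the translates and a choice of signs, let $\chi$ be the corresponding sum of translates of $\pm\vartheta\phi$. For small $c$ its increments are at most 1, and the exponent in Davies' bound is at most $\vartheta\delta/2$ per translate. Summing over subsets and signs gives
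$$\mathbb E_\pi\, e^{\vartheta\delta N'/2}\le3^N.$$

The process started from $P_s$ has relative entropy $L^2f(s)$ with respect to the stationary process. The entropy inequality yields $\frac12\vartheta\delta\,\mathbb EN'\le L^2f(s)+N\log3$. Divide by $N$ and use translation invariance. ∎

### 6.4 Proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* By (5.1) there is $t^*\in[t/2,t]$ with
$$D(P_{t^*})\le\frac Ct\big(f(t/2)-f(t)\big).$$
Choose $J$ with $2^J$ of order $t^{1/4}$. Apply Lemma 6.3 on the intervals $[2^{-j}t^*,2^{1-j}t^*]$, $1\le j\le J$, with $\delta=2^{-j/4}\kappa/20$, and on $[0,2^{-J}t^*]$ with $\delta=\kappa/4$. The covariance assumption gives $\mathbb P(|\bar\eta_0-\rho|\ge\kappa/4)\le Ct^{-c}$. Since $f$ is decreasing,
$$P_{t^*}(|\bar\eta-\rho|\ge\kappa)\le\frac C\Theta\sum_{j\ge1}2^{-j/2}f(2^{-j-1}t)+Ct^{-c}.$$
Now apply Lemma 6.2 to $P_{t^*}$. For $t\ge t_0(\Theta)$,
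$$f(t)\le C_1\Theta\big(f(t/2)-f(t)\big)+\frac{C_1}\Theta\sum_{j\ge1}2^{-j/2}f(2^{-j-1}t)+C_1t^{-c_1}, \tag{6.3}$$
where $C_1$ and $c_1$ do not depend on $\Theta$ or $L$.

Let $c\le\min(c_1,\frac14)$, and suppose that $f(s)\le As^{-c}$ for all $0<s\le t/2$. Then (6.3) gives
$$(1+C_1\Theta)f(t)\le At^{-c}\Big(C_1\Theta\,2^c+\frac{10C_1}\Theta+\frac{C_1}A\Big).$$
Choose $\Theta\ge40C_1$, and then $c$ so small that $C_1\Theta(2^c-1)\le\frac14$. Finally choose $A\ge2C_1$ so large that the assumed bound holds up to time $t_0$. Then $f(t)\le At^{-c}$. By induction this holds for all $t\le\sqrt L$. Let $L\to\infty$. ∎

*Proof of Corollary 1.2.* Let $N_k$ be the total length of the contours of length at least $k$ in a box $\Lambda$ with vacant boundary. Under $\mu^0_\Lambda$, a given family of contours is present with probability at most $\prod_\gamma e^{-b|\gamma|}$. Hence
$$\log\mu^0_\Lambda(e^{N_k})\le\sum_{|\gamma|\ge k}e^{-(b-1)|\gamma|}\le|\Lambda|\,e^{-bk/2}.$$
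Apply the entropy inequality and let $\Lambda\uparrow\mathbb Z^2$. The first probability in the corollary is then at most $F(P_t)+e^{-bk/2}$.

If $\eta(x)\ne\eta(y)$, then some contour separates $x$ from $y$, and it crosses a fixed geodesic between them. If it does so at distance $j$ from the nearer endpoint, its length is at least $\max(4,j)$. Summing the first bound along the geodesic gives the second. ∎

## References

[1] S. Baldassarri, A. Gaudillière, F. den Hollander, F.R. Nardi, E. Olivieri and E. Scoppola, Homogeneous nucleation for two-dimensional Kawasaki dynamics, arXiv:2406.02099.

[2] A. Bovier, F. den Hollander and C. Spitoni, Homogeneous nucleation for Glauber and Kawasaki dynamics in large volumes at low temperatures, *Ann. Probab.* 38 (2010).

[3] N. Cancrini, F. Cesi and F. Martinelli, The spectral gap for the Kawasaki dynamics at low temperature, *J. Stat. Phys.* 95 (1999).

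[4] L. Coquille and Y. Velenik, A finite-volume version of Aizenman–Higuchi theorem for the 2d Ising model, *Probab. Theory Relat. Fields* 153 (2012).

[5] E.B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, *Amer. J. Math.* 109 (1987).

[6] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[7] S. Ganguly and R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

[8] R. Gheissari and A. Sly, Rapid phase ordering of Ising dynamics on $\mathbb Z^2$, arXiv:2605.08052.

[9] M.Z. Guo, G.C. Papanicolaou and S.R.S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Commun. Math. Phys.* 118 (1988).

[10] R.V. Kohn and F. Otto, Upper bounds on coarsening rates, *Commun. Math. Phys.* 229 (2002).

[11] R. Kotecký and D. Preiss, Cluster expansion for abstract polymer models, *Commun. Math. Phys.* 103 (1986).

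[12] I.M. Lifshitz and V.V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, *J. Phys. Chem. Solids* 19 (1961).

[13] E. Lubetzky, F. Martinelli, A. Sly and F.L. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality, *J. Eur. Math. Soc.* 15 (2013).

[14] F. Martinelli, Lectures on Glauber dynamics for discrete spin models, Lecture Notes in Mathematics 1717, Springer, 1999.

[15] V.V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.

[16] J. Quastel, Bulk diffusion in a system with site disorder, *Ann. Probab.* 34 (2006).

[17] R.H. Schonmann, Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region, *Commun. Math. Phys.* 161 (1994).

[18] R.H. Schonmann and S.B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, *Commun. Math. Phys.* 194 (1998).

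[19] H. Spohn, Interface motion in models with stochastic dynamics, *J. Stat. Phys.* 71 (1993).
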